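\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\divg}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hs}{\R^n_+}
\newcommand{\chs}{\overline{\R^n_+}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pucci}{\mathcal{M}^-}

\begin{document}
\title[A Liouville theorem for the $p$-Laplacian in a half-space]{A Liouville theorem for the $p$-Laplacian in a half-space via the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for $-\Delta_pu=u^q$ in a half-space of $\R^n$ has no positive solution which is monotone in the normal direction, and none which is bounded on strips, for all $n\ge2$, $p>1$ and $q>p-1$. For $p\neq2$ this was known only under an upper bound on $q$ or on $n$. More generally, monotone solutions of $-\Delta_pu=f(u)$ are one-dimensional for every smooth positive $f$ satisfying one condition at zero and one at infinity. Convexity of $f$ is not needed, so the result is also new for the Laplacian. The proof is a sliding argument for the linearized equation.
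\end{abstract}

\maketitle

\section{Introduction}

When solutions of a quasilinear elliptic equation are blown up near a smooth boundary, one is led to the problem
\begin{equation}\label{princ}
-\Delta_pu=f(u),\quad u>0\quad\mbox{in }\hs,\qquad u=0\quad\mbox{on }\partial\hs .
\end{equation}
Here $\hs=\{(x',x_n):x_n>0\}$, $n\ge2$, $\Delta_pu=\divg(|Du|^{p-2}Du)$, $1<p<\infty$, and $f$ is positive on $(0,\infty)$. The model is the Lane--Emden nonlinearity $f(s)=s^q$ with $q>p-1$. If $p=2$, it is known that there is no bounded solution, whatever the value of $q$. If $p\ne2$, this has been proved only for $q$ below a threshold which is finite in high dimensions.

\medskip

In this paper we remove the threshold. We call a solution \emph{monotone} if $u_n:=\partial u/\partial x_n\ge0$, and we prove the following.

\medskip

{\it Let $n\ge2$, $p>1$ and $f(s)=s^q$ with $q>p-1$. Then \eqref{princ} has no monotone solution, and no solution which is bounded on each strip $\{0<x_n<R\}$.}

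\medskip

The exact form of $f$ matters little. Suppose for instance that $f$ is continuous on $[0,\infty)$, positive and smooth on $(0,\infty)$, and that $sf'(s)/f(s)$ has a finite limit as $s\searrow0$ and is bounded above as $s\to\infty$. We show that every monotone solution is then a function of $x_n$ alone. Hence a monotone solution exists if and only if $\int_0^\infty f<\infty$. Precise statements are given in Theorem~\ref{main} and Corollary~\ref{LE}. We make no claim about solutions which are neither monotone nor bounded on strips.

Our method comes from the work of Armstrong and Sirakov \cite{AS} on supersolutions in exterior domains and cones. They slide a fundamental solution underneath a supersolution, and in the critical case prove two incompatible facts about the best constant in this comparison: it stays bounded, and it increases by a fixed amount from each dyadic scale to the next. For large $q$ the inequality $-\Delta_pu\ge u^q$ does have positive solutions in $\hs$, so their argument cannot be applied to $u$ itself. We apply it to the linearized equation, with $u_n$ in the role of the fundamental solution. There are three ingredients:
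\begin{enumerate}
\item[(H1)] the linearized equation has a strict subsolution $\varphi\le|Du|$, which equals $|Du|$ on the boundary and can be taken arbitrarily close to $|Du|$;
\item[(H2)] the ratio $\varphi/u_n$ is bounded;
\item[(H3)] if this ratio exceeds $1$ somewhere, then its maximum over a half-ball grows by a fixed factor each time the radius is multiplied by $4$.
\end{enumerate}
Together they give $|Du|\le u_n$, which is the one-dimensional symmetry. The main new point is (H1). The computation behind it is of Bernstein type, and involves the curvature term of Sternberg and Zumbrun \cite{SZ}. For (H2) we adapt Korevaar's proof \cite{K} of the interior gradient bound for the mean curvature equation.

\medskip

We now review what was known. For $p=2$ and $f(s)=s^q$, Gidas and Spruck \cite{GS} excluded all solutions when $q\le(n+2)/(n-2)$. Dancer \cite{D} observed that a bounded solution is monotone and yields an entire solution in $\R^{n-1}$. Farina \cite{F} used the stability of this limit to reach the Joseph--Lundgren exponent of $\R^{n-1}$. Chen, Lin and Zou \cite{CLZ} excluded bounded solutions for every $q>1$. Their method was extended to certain unbounded solutions by Sirakov and Souplet \cite{SS}, and to all monotone solutions by Dupaigne, Sirakov and Souplet \cite{DSS}; see also \cite{DFP}, and \cite{LS} for systems. The proofs in \cite{CLZ,SS,DSS} rest on a differential inequality for $u_{nn}$, which requires both the linearity of the operator and the convexity of $f$. Without convexity, the one-dimensional symmetry of bounded solutions is a question of Berestycki, Caffarelli and Nirenberg \cite{BCN}. For $f\ge0$ it was proved by Dupaigne and Farina \cite{DF} in dimensions $n\le11$. Our theorem has no restriction on the dimension. On the other hand, it does not cover every convex $f$ allowed in \cite{DSS}, such as $e^s-1$.

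For $p\ne2$, Zou \cite{Z} treated subcritical exponents. Farina, Montoro and Sciunzi \cite{FMS1,FMS2,FMS3}, and these authors with Riey \cite{FMRS}, proved monotonicity for solutions with bounded gradient and locally Lipschitz $f$. They deduced nonexistence from Liouville theorems in $\R^{n-1}$. For $p>2$ this uses the results of \cite{DFSV} on stable solutions, and it stops at an exponent of Joseph--Lundgren type, which is finite when $n-1>p(p+3)/(p-1)$. Beyond that exponent stable entire solutions exist, and the reduction gives no contradiction. See \cite{GaS} for recent results in restricted ranges of exponents. To our knowledge, no theorem valid for all $q$ and $n$ was available for any $p\neq2$.

\medskip

In Section~\ref{simple} we prove (H3) in an abstract form and explain, for the Laplacian, what else is needed. Section~\ref{prelim} contains the construction in (H1). The main results are stated and proved in Section~\ref{liouville}, except for the monotonicity of solutions bounded on strips, which is shown in Section~\ref{strips}. Section~\ref{epi} extends the method to epigraphs.

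\section{A simple sliding argument}\label{simple}

Set $\lambda:=\min\{1,p-1\}$ and $\Lambda:=\max\{1,p-1\}$, and let
\[
\pucci(N):=\inf\{\trace(aN):\lambda I\le a\le\Lambda I\}
\]
be the Pucci operator. We write $B_r^+:=B_r\cap\hs$. The next lemma is of Phragm\'en--Lindel\"of type, and its proof follows the scale-by-scale argument of \cite{AS}.

\begin{lem}\label{gain}
Let $V:\chs\to[-\infty,\infty)$ be upper semicontinuous and bounded above, with $V\le0$ on $\partial\hs$. Assume there is a constant $C_0$ such that
\begin{equation}\label{visc}
\pucci(D^2\psi(x))\le C_0|D\psi(x)|^2
\end{equation}
whenever $V(x)>0$, $\psi$ is smooth near $x$, and $V+\psi$ has a local maximum at $x$. Then $V\le0$.
\end{lem}

\begin{proof}
Let $z(x):=|x+e_n|^{-m}-4^{-m}$, with $m>0$ so large that $\lambda(m+1)>\Lambda(n-1)$. Then for some $c_1>0$,
\[
z\le1\ \mbox{ and }\ \pucci(D^2z)\ge c_1\ \mbox{ in }\overline{B_4^+},\qquad z\ge c_1\ \mbox{ in }\overline{B_1^+},\qquad z\le0\ \mbox{ on }\partial B_4\cap\chs .
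\]
Let $M(r)$ be the maximum of $V$ on $\overline{B_r^+}$, and suppose that $M(r_0)>0$. Fix $0<\gamma\le M(r_0)$ so small that $\gamma C_0|Dz|^2<c_1$ in $B_4^+$. For $r\ge r_0$ put $\psi(x):=\gamma z(x/r)$. Then \eqref{visc} fails at every point of $B_{4r}^+$.

We claim that $V+\psi\le M(4r)$ in $\overline{B_{4r}^+}$. Otherwise, at a maximum point of $V+\psi$ we would have $\psi>0$ and $V>M(4r)-\gamma\ge0$. Such a point lies in $B_{4r}^+$, contrary to the hypothesis. The claim gives
\[
M(4r)\ge M(r)+c_1\gamma\qquad\mbox{for every }r\ge r_0 ,
\]
which is impossible since $V$ is bounded above.
\end{proof}

To see how the lemma will be used, suppose that $p=2$ and $u_n>0$. The function $V:=\log(|Du|/u_n)$ vanishes on $\partial\hs$, and the conclusion $V\le0$ would say that $u$ is one-dimensional. At a maximum of $V+\psi$, the formulas of the next section give
\[
0\ge E+\Delta\psi+|D\psi|^2+2D\log|Du|\cdot D\psi,\qquad D\log|Du|=-f(u)\frac{Du}{|Du|^2}+O(\sqrt E),
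\]
where $E\ge0$ is a curvature term. The part of size $\sqrt E$ is absorbed by $E$, but the part containing $f$ is not. Moreover, there is no evident reason for $V$ to be bounded. We resolve both difficulties by multiplying $|Du|$ by a factor which produces a positive term of the size of $(f(u)/|Du|)^2$.

\section{Preliminaries}\label{prelim}

\subsection{Several properties of solutions}
Let $F(s):=\int_0^sf$. Our hypotheses on $f$ are:
\begin{enumerate}
\item[(f1)] $f\in C([0,\infty))\cap C^2((0,\infty))$, and $f>0$ on $(0,\infty)$;
\item[(f2)] $\limsup_{s\searrow0}F(s)f'(s)/f(s)^2<1$;
\item[(f3)] $\limsup_{s\to\infty}sf'(s)/f(s)<\infty$.
\end{enumerate}
If $sf'(s)/f(s)\to q\in[0,\infty)$ as $s\searrow0$, then $Ff'/f^2\to q/(q+1)$ by l'H\^opital's rule, so (f2) holds. The three hypotheses imply that, for some $\delta\in(0,1)$ and $K\ge0$,
\begin{equation}\label{fineq}
\frac{f'(s)}{f(s)}\le(1-\delta)\frac{f(s)}{F(s)}+\frac K{1+s}\qquad\mbox{for all }s>0 .
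\end{equation}
In this section and the next, $c$ and $C$ are positive constants depending only on $n,p,\delta,K$, unless we say otherwise.

A \emph{solution} of \eqref{princ} is a function $u\in C^1(\chs)$ which satisfies the equation weakly. Locally bounded weak solutions are $C^{1,\alpha}$ up to the flat boundary, with local estimates in terms of the suprema of $u$ and $f(u)$ \cite{DB,T,L}. By the Hopf lemma \cite{V}, we have $|Du|=u_n>0$ on $\partial\hs$. Thus the critical set $Z:=\{Du=0\}$ is a closed subset of $\chs$ which does not meet the boundary. By Schauder theory, $u\in C^3(\hs\setminus Z)$.

In $\hs\setminus Z$ we use the notation
\[
w:=|Du|,\qquad\nu:=\frac{Du}w,\qquad N:=\frac{D^2u}w,\qquad\xi:=D\log w=N\nu,\qquad X:=\frac{f(u)}{w^{p-1}}>0,
\]
\[
a:=I+(p-2)\nu\otimes\nu,\qquad|y|_a^2:=ay\cdot y,\qquad\Pi:=I-\nu\otimes\nu,
\]
\[
H:=\trace(\Pi N\Pi),\qquad E:=|\Pi N\Pi|^2+(p-1)|\Pi\xi|^2 .
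\]
Note that $\lambda I\le a\le\Lambda I$. The equation reads $\trace(aN)=-X$, that is,
\begin{equation}\label{eqH}
H+(p-1)\,\xi\cdot\nu=-X .
\end{equation}
It follows that
\begin{equation}\label{sizes}
H^2\le CE,\qquad X\le C|N|,\qquad X^2\le C(E+|\xi|^2),\qquad|N|^2\le C(E+X^2).
\end{equation}
Define
\[
L\phi:=\trace(aD^2\phi)+b\cdot D\phi,\qquad b:=(p-2)(2\Pi\xi-X\nu),\qquad d:=f'(u)w^{2-p}.
\]
Then, for $k=1,\dots,n$,
\begin{equation}\label{lin}
Lu=-(p-1)Xw,\qquad(L+d)u_k=0,\qquad(L+d)w=Ew .
\end{equation}
The first identity is immediate. For the second, differentiate $\trace(aD^2u)+f(u)w^{2-p}=0$, using $\partial_k\nu=\Pi Du_k/w$ and $\partial_kw=\nu\cdot Du_k$. The third follows from
\[
Lw=\sum_k\nu_kLu_k+w^{-1}\sum_{i,j,k,l}a_{ij}\Pi_{kl}u_{ki}u_{lj}.
\]

\begin{lem}\label{pos}
If $u$ is a monotone solution, then $u_n>0$ in $\chs\setminus Z$.
\end{lem}

\begin{proof}
By \eqref{lin} and the strong maximum principle, on each component $D$ of $\hs\setminus Z$ either $u_n>0$ or $u_n\equiv0$. In the second case, $u$ and $Du$ are constant on vertical segments in $D$. A segment going down from a point of $D$ therefore never meets $Z$, and it reaches $\partial\hs$. Then $u=0$ on this segment, which is absurd.
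\end{proof}

\subsection{A strict subsolution of the linearized equation}
The quantity $E$ does not control the second derivative of $u$ in the direction $\nu$. The following modification of $w$ controls the whole Hessian.

\begin{prop}\label{sub}
Assume (f1)--(f3), and let $u$ solve \eqref{princ}. There are constants $\ep_0,c_0>0$, depending only on $n,p,\delta,K$, and functions $G\ge|N|$ and $\Psi\le0$, with the following properties.
\begin{enumerate}
\item[(i)] $\Psi\in C(\chs\setminus Z)\cap C^2(\hs\setminus Z)$, $\Psi=0$ on $\partial\hs$, and $\Psi(x)\to-\infty$ as $x$ tends to any point of $Z$.
\item[(ii)] For $0<\ep\le\ep_0$, the function $\varphi:=we^{\ep\Psi}$ satisfies
\[
(L+d)\varphi\ge c_0\ep\,G^2\varphi\qquad\mbox{in }\hs\setminus Z .
\]
\item[(iii)] $D\log\varphi=\alpha_1\xi+\alpha_2\nu$, with scalar functions $|\alpha_1|\le C$ and $|\alpha_2|\le CG$.
\end{enumerate}
\end{prop}

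\begin{proof}
Let $g:=\frac1p\log F$ and
\[
\tau:=\log w-g(u),\qquad Y:=g'(u)w=\frac{f(u)w}{pF(u)},\qquad W:=\frac w{1+u}.
\]
Observe that
\begin{equation}\label{XY}
X=pe^{-p\tau}Y,\qquad D\tau=\xi-Y\nu .
\end{equation}
With $\kappa:=\delta/8$, put $\chi(\tau):=-\kappa^{-1}\log(1+e^{-\kappa\tau})$. Then
\[
\chi\le\min\{0,\tau\},\qquad0<\chi'=\frac1{1+e^{\kappa\tau}}<1,\qquad\chi''\ge-\kappa\chi' .
\]
For a constant $A>0$ to be chosen, we define
\[
\Psi:=\chi(\tau)-A\log(1+u),\qquad G:=|N|+\chi'Y+W .
\]
Since $\tau\to+\infty$ at the boundary and $\tau\to-\infty$ at $Z$, we have (i). For $\ep\le1$, property (iii) follows from
\[
D\log\varphi=(1+\ep\chi')\xi-\ep(\chi'Y+AW)\nu .
\]

To prove (ii), let $\widetilde L\phi:=L\phi+2a\xi\cdot D\phi$. By \eqref{lin},
\begin{equation}\label{prod}
\frac{(L+d)\varphi}\varphi=E+\ep\widetilde L\Psi+\ep^2|D\Psi|_a^2 .
\end{equation}
By \eqref{eqH} and \eqref{lin}, for any $C^2$ function $k$ of one variable,
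\begin{equation}\label{two}
\begin{split}
\widetilde L\log w&=E+|\xi|_a^2-d,\\
\widetilde L\,k(u)&=-k'(u)w\big((p+1)X+2H\big)+(p-1)k''(u)w^2 .
\end{split}
\end{equation}
Let $\Theta:=w\,(f/F-f'/f)(u)$. Then $d=(pY-\Theta)X$ and $g''(u)w^2=-Y\Theta$, so that
\[
\widetilde L\tau=E+|\xi|_a^2+XY+2HY+\Theta\big(X+(p-1)Y\big).
\]
By \eqref{fineq} we have $\Theta\ge p\delta Y-KW$. Set $\mu:=p(p-1)\delta$. Dropping the nonnegative terms $E$ and $XY$, and using Young's inequality and $H^2\le CE$, we obtain
\[
\widetilde L\tau\ge|\xi|_a^2+\tfrac\mu2Y^2-KWX-C(E+W^2).
\]
By \eqref{XY} and the choice of $\kappa$, we have $\kappa|D\tau|_a^2\le\frac14|\xi|_a^2+\frac\mu4Y^2$. Therefore
\[
\widetilde L\chi(\tau)\ge\chi'\big(\widetilde L\tau-\kappa|D\tau|_a^2\big)\ge\chi'\big(\tfrac12|\xi|_a^2+\tfrac\mu4Y^2\big)-KWX-C_1(E+W^2).
\]
Next, \eqref{two} gives
\[
\widetilde L\big(-\log(1+u)\big)=W\big((p+1)X+2H\big)+(p-1)W^2\ge WX+\tfrac{p-1}2W^2-CE .
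\]
Fix $A\ge K$ with $A(p-1)/2\ge C_1+1$. Then
\[
\widetilde L\Psi\ge\chi'\big(\tfrac12|\xi|_a^2+\tfrac\mu4Y^2\big)+W^2-C_2E .
\]
With $\ep_0:=\min\{1,1/(2C_2)\}$, we conclude from \eqref{prod} that
\[
\frac{(L+d)\varphi}\varphi\ge c\,\ep S,\qquad S:=E+\chi'|\xi|^2+\chi'Y^2+W^2 .
\]

It remains to check that $G^2\le CS$. By \eqref{sizes}, it is enough to show that $X^2\le CS$. If $\tau\le0$, then $\chi'\ge\frac12$, and this follows from $X^2\le C(E+|\xi|^2)$. If $\tau>0$, then $\chi'\ge\frac12e^{-\kappa\tau}$, and \eqref{XY} gives $X^2=p^2e^{-2p\tau}Y^2\le2p^2\chi'Y^2$.
\end{proof}

\section{The Liouville theorems}\label{liouville}

\subsection{Statement of the main results}

\begin{thm}\label{main}
Let $n\ge2$ and $p>1$, and assume (f1)--(f3). Then every monotone solution of \eqref{princ} depends only on $x_n$, and is unbounded. A monotone solution exists if and only if $\int_0^\infty f<\infty$.
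\end{thm}

In Theorem~\ref{mono} below we show that solutions which are bounded on strips are monotone, provided that $f(s)=o(s^{p-1})$ as $s\searrow0$. For a bounded solution, (f3) can be arranged by changing $f$ outside the range of $u$. This yields the following.

\begin{cor}\label{LE}
Let $n\ge2$ and $p>1$.
\begin{enumerate}
\item[(i)] If $f(s)=s^q$ with $q>p-1$, then \eqref{princ} has no monotone solution, and no solution which is bounded on each strip $\{0<x_n<R\}$.
\item[(ii)] If $f$ satisfies (f1) and (f2), and $f(s)=o(s^{p-1})$ as $s\searrow0$, then \eqref{princ} has no bounded solution.
\end{enumerate}
\end{cor}

\subsection{Proof of Theorem~\ref{main}}
Let $u$ be a monotone solution, and fix $0<\ep\le\ep_0$. Take $\varphi$ from Proposition~\ref{sub} and extend it by zero to $Z$. Then $\varphi$ is continuous on $\chs$, $\varphi\le w$, and $\varphi=u_n$ on $\partial\hs$.

We first record what happens at a touching point. Let $\sigma\ge0$ and $h:=u_n+\sigma$, and let $\psi$ be smooth. Suppose that $\log\varphi-\log h+\psi$ has a local maximum at a point of $\hs\setminus Z$. At this point
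\begin{equation}\label{first}
Du_n=h\,(D\log\varphi+D\psi),
\end{equation}
and, since $Lh=-du_n$,
\[
0\ge\frac{L\varphi}\varphi+\frac{du_n}h+L\psi+|D\log h|_a^2-|D\log\varphi|_a^2 .
\]
Inserting \eqref{first} and Proposition~\ref{sub}(ii), we obtain
\begin{equation}\label{second}
0\ge c_0\ep G^2-|d|\frac\sigma h+\trace(aD^2\psi)+|D\psi|_a^2+B\cdot D\psi,
\end{equation}
where $B:=b+2aD\log\varphi$. By \eqref{sizes} and Proposition~\ref{sub}(iii), the vector $B$ is a combination of $\xi$ and $\nu$ with coefficients bounded by $C$ and $CG$, respectively. Hence
\begin{equation}\label{drift}
|B|\le CG,\qquad|B\cdot e_n|\le C|\xi\cdot e_n|+CG\,u_n/w .
\end{equation}

\medskip

\noindent\emph{Step 1: the ratio $\varphi/u_n$ is bounded.} For $R>0$, and $\beta\in(0,1)$ to be chosen, let
\[
\eta(x):=1-\frac{x_n}R-\beta^2\frac{|x'|^2}{R^2},\qquad P:=\{x\in\chs:\eta(x)\ge0\}.
\]
The set $P$ is compact, and $\eta\le1$ in $P$. We claim that $\beta$ can be chosen, independently of $R$ and $\sigma$, so that the following holds:
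\begin{equation}\label{claim}
\parbox{0.82\textwidth}{if $\eta^2\varphi/h$ has a local maximum at a point of $\hs\setminus Z$ at which $\eta>0$ and $|d|\sigma/h\le\frac12c_0\ep G^2$, then $h>\beta w$ at this point.}
\end{equation}

Suppose instead that $h\le\beta w$. Take $\psi:=2\log\eta$ and $t:=1/(R\eta)$. Then
\[
|\partial_n\psi|=2t,\qquad|D_{x'}\psi|\le4\beta t,
\]
\[
\trace(aD^2\psi)+|D\psi|_a^2=\frac{2|D\eta|_a^2}{\eta^2}+\frac{2\trace(aD^2\eta)}\eta\ge(2\lambda-C\beta^2)t^2 .
\]
The key observation is that $\nu\cdot Du_n=w\,\xi\cdot e_n$. Taking the scalar product of \eqref{first} with $\nu$ therefore gives $|\xi\cdot e_n|\le C\beta(G+t)$. Also $u_n/w\le\beta$. By \eqref{drift},
\[
|B\cdot D\psi|\le C\beta\,t\,(G+t),
\]
and \eqref{second} becomes
\[
0\ge\tfrac12c_0\ep G^2+(2\lambda-C\beta)t^2-C\beta\,Gt .
\]
Since $t>0$, this is impossible if $\beta=c\sqrt\ep$ with $c$ small. This proves \eqref{claim}.

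For $\sigma>0$, the continuous function $\eta^2\varphi/(u_n+\sigma)$ attains a positive maximum over $P$ at some point $x_\sigma$. Along a sequence $\sigma\to0$ we have $x_\sigma\to\bar x\in P$. There are two cases.

Suppose that $\bar x\in Z$. Then $u(\bar x)>0$, and at the points $x_\sigma\in\hs\setminus Z$ we have $w\to0$ and $X\to\infty$. Since $d=wXf'(u)/f(u)$ and $X\le CG$, it follows that $d=o(G^2)$ there. So \eqref{claim} applies for small $\sigma$, and $\eta^2\varphi/(u_n+\sigma)\le1/\beta$ in $P$.

Suppose that $\bar x\notin Z$. Then $u_n(\bar x)>0$ by Lemma~\ref{pos}. Letting $\sigma\to0$, we see that $\bar x$ is a maximum point of $\eta^2\varphi/u_n$ in $P\setminus Z$, and in particular $\eta(\bar x)>0$. If $\bar x\in\partial\hs$, the maximum is at most $1$. Otherwise it is at most $1/\beta$, by \eqref{claim} with $\sigma=0$.

In both cases $\eta^2\varphi\le u_n/\beta$ in $P$. Sending $R\to\infty$, we find that
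\begin{equation}\label{bound}
\varphi\le C\ep^{-1/2}u_n\qquad\mbox{in }\chs .
\end{equation}

\medskip

\noindent\emph{Step 2: the ratio is at most $1$.} Let $V:=\log(\varphi/u_n)$ outside $Z$, and $V:=-\infty$ on $Z$. Estimate \eqref{bound}, with $\ep/2$ in place of $\ep$, gives
\[
V\le\log(C\ep^{-1/2})+\tfrac\ep2\Psi .
\]
Thus $V$ is bounded above and, by Proposition~\ref{sub}(i), it is upper semicontinuous on $\chs$. It vanishes on $\partial\hs$. If $V+\psi$ has a local maximum at a point where $V>0$, then \eqref{second} with $\sigma=0$ and \eqref{drift} yield
\[
\pucci(D^2\psi)\le\trace(aD^2\psi)\le CG|D\psi|-c_0\ep G^2\le C\ep^{-1}|D\psi|^2 .
\]
Lemma~\ref{gain} now shows that $we^{\ep\Psi}\le u_n$ outside $Z$. The function $\Psi$ does not depend on $\ep$. Letting $\ep\to0$, we obtain $|Du|\le u_n$ in $\hs$. Hence $u$ depends only on $x_n$.

\medskip

\noindent\emph{Step 3: the one-dimensional problem.} We have $u'\ge0$ and $((u')^{p-1})'=-f(u)$. If $u$ were bounded, $f(u)$ would be bounded below by a positive constant for $x_n\ge1$, which is incompatible with $u'\ge0$. So $u\to\infty$. Since $\frac{p-1}p(u')^p+F(u)$ is constant, $F$ is bounded. Conversely, if $F$ is bounded and $k>\sup F$, then $\frac{p-1}p(u')^p=k-F(u)$, $u(0)=0$, defines a monotone solution. \qed

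\section{Solutions bounded on strips}\label{strips}

Let $\Sigma_R:=\{0<x_n<R\}$. In this section constants may depend on $u$.

\begin{thm}\label{mono}
Let $n\ge2$ and $p>1$. Assume (f1), and that $f(s)=o(s^{p-1})$ as $s\searrow0$. Then every solution of \eqref{princ} which is bounded on each $\Sigma_R$ is monotone.
\end{thm}

For $f$ Lipschitz near zero, results of this kind are due to \cite{FMS1,FMS2,FMS3,FMRS}. We give a proof because we also need $f(s)=s^q$ with $p-1<q<1$. We use the method of moving planes. The rescaling in Lemma~\ref{small} is as in \cite{FMS3}, and the exclusion of regions of local symmetry goes back to \cite{DS}.

\begin{lem}\label{strict}
Let $B$ be a ball, and let $v_1\le v_2$ belong to $C^{1,\alpha}(\overline B)$. If $-\Delta_pv_1+\gamma\le-\Delta_pv_2$ weakly in $B$ for a constant $\gamma>0$, then $v_1<v_2$ at the center of $B$.
\end{lem}

\begin{proof}
Suppose that $\omega:=v_2-v_1$ vanishes at the center. As $\omega\ge0$, we have $|D\omega|\le C\omega^{\alpha/(1+\alpha)}$ in $\frac12B$. Hence, for some $\theta>0$, the vector field
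\[
J:=|Dv_2|^{p-2}Dv_2-|Dv_1|^{p-2}Dv_1
\]
satisfies $|J|\le C\omega^\theta$ there. Also $J\cdot D\omega\ge0$. Take $0\le\zeta\in C_c^\infty(\frac12B)$ with $\zeta=1$ near the center. For small $s>0$, set $I_m:=\int_{\frac12B}(s-\omega)^+\zeta^m$. Testing the inequality with $(s-\omega)^+\zeta^m$ gives $\gamma I_m\le Cms^\theta I_{m-1}$ for $m\ge1$. Thus $I_m\le C_ms^{1+m\theta}$. On the other hand, $I_m\ge cs^{1+n}$ because $\omega$ is Lipschitz. Choosing $m>n/\theta$ and letting $s\to0$, we reach a contradiction.
\end{proof}

Let $u$ be as in Theorem~\ref{mono}, and let $\mathcal U$ be the closure in $C^1_{\rm loc}(\chs)$ of the set of horizontal translates of $u$. By the $C^{1,\alpha}$ estimates, $\mathcal U$ is compact, and its elements are uniformly bounded in $C^1(\overline\Sigma_R)$ for each $R$. By the strong maximum principle, each $v\in\mathcal U$ is either zero or a solution of \eqref{princ}.

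\begin{lem}\label{small}
For each $R>0$ there is $c_R>0$ such that every nonzero $v\in\mathcal U$ satisfies $\partial_nv>0$ in $\overline\Sigma_R\cap\{v<c_R\}$.
\end{lem}

\begin{proof}
Otherwise, after translations, there are nonzero $v_k\in\mathcal U$ and $t_k\in[0,R]$ with $v_k(t_ke_n)\to0$ and $\partial_nv_k(t_ke_n)\le0$. We may assume that $v_k\to v$ in $\mathcal U$. If $v\ne0$, then $t_k\to0$, which contradicts the Hopf lemma for $v$.

If $v=0$, then $\hat v_k:=v_k/v_k(e_n)$ solves $-\Delta_p\hat v_k=\theta_k\hat v_k^{p-1}$, where $\theta_k\to0$ uniformly on bounded sets. The Harnack inequality \cite{Tr}, applied along chains of balls, gives $\hat v_k\le Cx_n^{-C}$ on bounded sets. So a small positive power of $\hat v_k$ is bounded in $L^1_{\rm loc}(\chs)$. The extension of $\hat v_k$ by zero is a subsolution, and the local maximum principle shows that $\hat v_k$ is locally bounded in $\chs$, uniformly in $k$. A subsequence therefore converges in $C^1_{\rm loc}(\chs)$ to a nonnegative $p$-harmonic function in $\hs$ which vanishes on $\partial\hs$. Every such function is a multiple of $x_n$ \cite{KSZ}. By the normalization the limit is $x_n$, contrary to $\partial_n\hat v_k(t_ke_n)\le0$.
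\end{proof}

\begin{proof}[Proof of Theorem~\ref{mono}]
Write $v^l(x):=v(x',2l-x_n)$. Let $\bar l$ be the supremum of the numbers $l\ge0$ such that $u\le u^m$ in $\Sigma_m$ for all $m\le l$. We must show that $\bar l=\infty$, so suppose that $\bar l<\infty$. Then $v\le v^{\bar l}$ in $\Sigma_{\bar l}$ for all $v\in\mathcal U$.

Put $R:=2\bar l+2$, and let $\mathcal I:=[c_R,\,c_R+\sup_{\Sigma_R}u]$. For nonzero $v\in\mathcal U$, $l\le\bar l+1$ and $x\in\Sigma_l$, we have
\begin{equation}\label{floor}
v(x)\ge v^l(x)\quad\Longrightarrow\quad v^l(x)\ge c_R .
\end{equation}
Indeed, if $v<c_R$ at the reflected point, then by Lemma~\ref{small} $v$ decreases strictly as we move down from that point.

Fix $T>0$ with $(p-1)T\min_{\mathcal I}f>\max_{\mathcal I}|f'|$. There are $l_k\searrow\bar l$ such that
\[
\delta_k:=\sup_{\Sigma_{l_k}}\,(u-u^{l_k})\exp(-Tu^{l_k})>0 .
\]
Since $Du$ is bounded on $\Sigma_R$, we have $\delta_k\to0$. Let $g_k(s):=s+\delta_ke^{Ts}$. By compactness there are $v_k\in\mathcal U$ and points $x_k\in\Sigma_{l_k}$ on the $x_n$-axis such that, with $\tilde v_k:=v_k^{l_k}$,
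\begin{equation}\label{touch}
v_k\le g_k(\tilde v_k)\quad\mbox{in }\Sigma_{l_k},\qquad\mbox{with equality at }x_k .
\end{equation}
By \eqref{floor}, both $v_k(x_k)$ and $\tilde v_k(x_k)$ lie in $\mathcal I$. Along a subsequence, $v_k\to v$ and $x_k\to\bar x$. Then $v(\bar x)\ge c_R$, so that $0<\bar x_n\le\bar l$. Moreover, \eqref{touch} implies that $v=v^{\bar l}$ and $Dv=Dv^{\bar l}$ at $\bar x$.

\medskip

\noindent\emph{Case 1: $Dv(\bar x)=0$.} In the weak sense,
\[
-\Delta_p\,g_k(\tilde v_k)=g_k'(\tilde v_k)^{p-1}f(\tilde v_k)-(p-1)g_k'(\tilde v_k)^{p-2}g_k''(\tilde v_k)|D\tilde v_k|^p .
\]
The right side is continuous. Since $D\tilde v_k(x_k)\to0$, its value at $x_k$ exceeds $f(v_k(x_k))$ by at least
\[
\delta_ke^{T\tilde v_k(x_k)}\Big((p-1)T\min_{\mathcal I}f-\max_{\mathcal I}|f'|-o(1)\Big).
\]
This is positive for large $k$. Lemma~\ref{strict}, applied in a small ball centered at $x_k$, contradicts \eqref{touch}.

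\medskip

\noindent\emph{Case 2: $Dv(\bar x)\ne0$.} Let $D$ be the set of points of $\Sigma_{2\bar l}$ at which $v=v^{\bar l}$ and $Dv=Dv^{\bar l}\ne0$. It contains $\bar x$ and is symmetric about the plane $\{x_n=\bar l\}$. Near a point of $D$, the difference $v^{\bar l}-v$ solves a linear uniformly elliptic equation with bounded coefficients, and it has one sign on each side of the plane. By the strong maximum principle, or by the Hopf lemma if the point lies on the plane, it vanishes near this point. So $D$ is open. By \eqref{floor} and continuity, $v=v^{\bar l}\in\mathcal I$ on $\overline D$. Hence $\overline D\subset\Sigma_{2\bar l}$, and $Dv=0$ on $\partial D$.

Since $f(v)$ is locally bounded, the field $|Dv|^{p-2}Dv$ belongs to $W^{1,2}_{\rm loc}(\hs)$ \cite{CM}. It is continuous and vanishes on $\partial D$. Its product with the indicator function of $D$ therefore belongs to $W^{1,2}_{\rm loc}(\R^n)$, and has divergence $-f(v)$ in $D$ and zero elsewhere. Testing with $e^{-s|x|}$, we get
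\[
\min_{\mathcal I}f\int_De^{-s|x|}\,dx\le s\,\sup_{\Sigma_R}|Dv|^{p-1}\int_De^{-s|x|}\,dx .
\]
This is false for small $s>0$.
\end{proof}

\section{Epigraphs}\label{epi}

The proof of Theorem~\ref{main} makes little use of the flatness of the boundary. Let
\[
\Omega:=\{x_n>\phi(x')\},\qquad\phi\in C^2(\R^{n-1}),\quad\phi\ge0,\quad|D\phi|\le\ell .
\]

\begin{thm}
Assume (f1)--(f3). Let $u\in C^1(\overline\Omega)$ be a positive solution of $-\Delta_pu=f(u)$ in $\Omega$, with $u=0$ on $\partial\Omega$ and $u_n\ge0$. Then
\begin{equation}\label{cone}
|D_{x'}u|\le\ell\,u_n\qquad\mbox{in }\Omega .
\end{equation}
If in addition $\liminf_{s\to\infty}s^{1-p}f(s)>0$, then no such solution exists.
\end{thm}

\begin{proof}
By the Hopf lemma, $0<w\le\sqrt{1+\ell^2}\,u_n$ on $\partial\Omega$. Lemma~\ref{pos} and Proposition~\ref{sub} hold in $\Omega$ with the same proofs. In Step~1 of the proof of Theorem~\ref{main} we replace $P$ by $P\cap\overline\Omega$. The only change is that a boundary maximum is now at most $\sqrt{1+\ell^2}$. In Step~2 we apply Lemma~\ref{gain} to
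\[
V:=\log(\varphi/u_n)-\log\sqrt{1+\ell^2},
\]
extended by $-\infty$ to $Z$ and to $\chs\setminus\overline\Omega$. Letting $\ep\to0$ gives $w\le\sqrt{1+\ell^2}\,u_n$, which is \eqref{cone}.

Fix $x_0\in\Omega$. By \eqref{cone}, we have $u\ge u(x_0)$ in the cone $x_0+\{y:y_n>\ell|y'|\}$. Under the additional hypothesis, $f(u)\ge cu^{p-1}$ there. For every $R>0$ the cone contains a ball $B_{2R}(y)$. Let $m:=\inf_{B_R(y)}u>0$. Then $u$ is a nonnegative supersolution in $B_{2R}(y)$, and $-\Delta_pu\ge cm^{p-1}$ in $B_R(y)$. After rescaling, the quantitative strong maximum principle \cite[Theorem~3.3]{AS} gives $m^{p-1}\ge c'R^pm^{p-1}$, with $c'>0$ independent of $R$. This is impossible for large $R$.
\end{proof}

\end{document}
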